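\documentclass{amsproc}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\RG}{\mathrm{G}}
\newcommand{\RN}{\mathrm{N}}
\newcommand{\RA}{\mathrm{A}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\nd}{\,\mathrm{d}}
\newcommand{\lee}{\preccurlyeq}
\newcommand{\gee}{\succcurlyeq}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\theoremstyle{plain}
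\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Special Points: Below the Square-Root Barrier]{The Second Moment of $\GL_3\times\GL_2$ $L$-functions at Special Points: Below the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a Hecke--Maass cusp form $\phi$ for $\SL_3(\BZ)$, and let $u_j$ be the Hecke--Maass cusp forms for $\SL_2(\BZ)$, with spectral parameters $t_j$. We show that the second moment of $L(1/2+it_j,\phi\times u_j)$ obeys the mean Lindel\"of bound on $T<t_j\leqslant T+T^{1/2-\delta}$ for an absolute constant $\delta>0$. The shortest intervals known before, due to Qi, had length $\sqrt T$. With harmonic weights, the usual factor $T^{\ve}$ is also replaced by $\log T$. The proof finds cancellation in the off-diagonal term by means of a random walk on $\SL_3(\BZ)\backslash\SL_3(\BR)$.
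\end{abstract}

\maketitle

\section{Introduction}

Fix a Hecke--Maass cusp form $\phi$ for $\SL_3(\BZ)$ with Fourier coefficients $A(d,n)$, where $A(1,1)=1$. Let $u_j$ run through an orthonormal Hecke basis of even or odd Maass cusp forms for $\SL_2(\BZ)$. We write $1/4+t_j^2$ for the Laplace eigenvalue of $u_j$, $\lambda_j(n)$ for its Hecke eigenvalues, and $\rho_j(1)$ for the coefficient of $\sqrt yK_{it_j}(2\pi y)e(x)$ in its Fourier expansion. The harmonic weight is $\omega_j=|\rho_j(1)|^2/\cosh\pi t_j$. The Rankin--Selberg $L$-function
\[
L(s,\phi\times u_j)=\sum_{d,n\geqslant1}\frac{A(d,n)\lambda_j(n)}{(d^2n)^s}
\]
has conductor of size $t_j^6$ at $s=1/2$, but only $t_j^3$ at the special point $s_j=1/2+it_j$.

Young \cite{You} obtained the mean Lindel\"of bound for the second moment of $L(s_j,\phi\times u_j)$ over $t_j\leqslant T$. Qi \cite{Qi} obtained it over $T<t_j\leqslant T+M$ for $\sqrt T\leqslant M\leqslant T$. A recent theorem of Li \cite{Li}, valid in every degree, reads in degree three
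\begin{equation}\label{1eq: known}
\sum_{T<t_j\leqslant T+M}|L(s_j,\phi\times u_j)|^2\ll T^{\ve}\big(MT+T^{3/2}\big),\qquad 1\leqslant M\leqslant T,
\end{equation}
so it stops at the same length. The obstruction at $M=\sqrt T$ is discussed in \cite[\S1.2]{Qi} and \cite{QQ}: the term $T^{3/2}$ is the square of the convexity bound for a single $L$-value. Our main result passes this barrier.

\begin{thm}\label{thm: main}
There is an absolute constant $\delta>0$ such that
\begin{equation}\label{1eq: main}
\sum_{T<t_j\leqslant T+M}\omega_j|L(s_j,\phi\times u_j)|^2\ll_\phi MT\log T
\end{equation}
whenever $T\geqslant2$ and $T^{1/2-\delta}\leqslant M\leqslant T$.
\end{thm}

The right side of \eqref{1eq: main} is the conjectured order of magnitude. Since $\omega_j\gg t_j^{-\ve}$ by \cite{Iwa}, positivity gives the following improvement of \eqref{1eq: known}.

\begin{cor}
For $1\leqslant M\leqslant T$ we have
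\[
\sum_{T<t_j\leqslant T+M}|L(s_j,\phi\times u_j)|^2\ll_{\phi,\ve}T^{\ve}\big(MT+T^{3/2-\delta}\big).
\]
In particular $L(s_j,\phi\times u_j)\ll_{\phi,\ve}t_j^{3/4-\delta/2+\ve}$.
\end{cor}

The Dirichlet polynomials in question have length $T^{3/2}$, which exceeds the size of the family once $M<\sqrt T$. Thus no large sieve inequality for arbitrary coefficients can give Theorem \ref{thm: main}. We deduce it from an asymptotic formula that is specific to the coefficients of $\phi$. Put
\begin{equation}\label{1eq: parameters}
M=T^{1/2-\delta},\qquad N_0=T^{3/2-5\delta},\qquad N_1=T^{3/2+\delta},
\end{equation}
and $h(t)=\sum_\pm\exp(-(t\pm T)^2/M^2)$. For a weight function $V$, let
\[
a(d,n)=\frac{A(d,n)V(d^2n)}{\sqrt{d^2n}},\qquad\lambda(n,t)=\sum_{ab=n}(a/b)^{it},
\]
\begin{align*}
\mathcal S(V)&=\frac12\sum_\pm\sum_j\omega_jh(t_j)\Big|\sum_{d,n}a(d,n)\lambda_j(n)(d^2n)^{\pm it_j}\Big|^2,\\
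\mathcal T(V)&=\frac1\pi\int_\BR\frac{h(t)}{|\zeta(1+2it)|^2}\Big|\sum_{d,n}a(d,n)\lambda(n,t)(d^2n)^{it}\Big|^2\nd t.
\end{align*}

\begin{thm}\label{thm: asymptotic}
Let $\delta>0$ be a sufficiently small absolute constant. Suppose that $V$ is smooth, is supported in $[1/2,2N_0]$ or in $[N_0,N_1]$, and satisfies $y^iV^{(i)}(y)\ll_i\log^iT$ for all $i\geqslant0$. Then
\[
\mathcal S(V)+\mathcal T(V)=\frac{2MT}{\pi\sqrt\pi}\sum_{d,n}|a(d,n)|^2+O_\phi\big(MT^{1-\delta}\big).
\]
\end{thm}

A sketch of the proof is given in \S\ref{sec: sketch}.

\subsection{Comparison with the Approach of Young, Qi, and Li}

We start as in \cite{Qi}, with the Kuznetsov formula and a rearrangement of the Kloosterman sums that goes back to Luo \cite{Luo} and Iwaniec--Li \cite{IL}. The papers \cite{You,Qi,Li} bound the off-diagonal term by a sum of squares, which they treat by the hybrid large sieve together with Vorono\"i summation or functional equations. As Li points out, the diagonal of that sum of squares is already of size $T^{3/2}$.

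We keep the off-diagonal term as a bilinear form. It becomes a correlation between two vectors in the representation generated by $\phi$, evaluated at points related by a nonlinear shear. Both vectors are nearly invariant under a unipotent flow. We alternate the shear with this flow many times. The shears that arise generate an infinite-dimensional pseudogroup, and this forces different words to reach almost the same point with different phases.

Several ideas come from elsewhere. The use of microlocalized vectors, and their equidistribution as a consequence of unipotent invariance, is due to Nelson and Venkatesh \cite{NV}. Proposition \ref{prop: equi} is a quantitative statement of that type. We prove it directly, by the polynomial drift of Ratner \cite{Rat}; much deeper effective results on this space are in \cite{Yan}. Near invariance of bump functions in the Kirillov model is a theme of \cite{JN,Nel}. Averaging along a flow before applying Cauchy's inequality and mixing is the method of Venkatesh \cite{Ven}, and the wave packets are those of C\'ordoba and Fefferman \cite{CF}. In \S\ref{sec: shear}, cancellation between words is in the spirit of Dolgopyat \cite{Dol}, and the pigeonholing of scales is in the spirit of Hochman \cite{Hoc}. No theorem from these nine papers is used.

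\subsection{Remarks}

The constant $\delta$ produced by the proof is extremely small, and we have not computed it. One expects \eqref{1eq: main} in the whole range $1\leqslant M\leqslant T$. That would imply the Weyl bound $L(s_j,\phi\times u_j)\ll t_j^{1/2+\ve}$, and our method falls far short of it, because it takes a high power of an operator for a small saving. We also use that $\phi$ is cuspidal, so the sixth moment of $L(s_j,u_j)$ is not covered.

\subsection*{Notation}

We write $e(x)=\exp(2\pi ix)$. Implied constants may depend on $\phi$, $\delta$ and $\ve$, and $T$ is large. The notation
\[
X\lee Y\qquad\text{means}\qquad X\ll T^{C\delta}Y\ \text{ with $C$ independent of $\delta$ and $\phi$}.
\]
The constant $C$ may depend on the other fixed parameters, such as the order of a derivative. Only boundedly many such estimates are used, and $\delta$ is chosen last. Thus a factor $\lee1$ is smaller than any previously fixed positive power of $T$. The oscillation $\sup_Ip-\inf_Ip$ is denoted by $\osc_Ip$.

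\section{Preliminaries}

\subsection{Kuznetsov Trace Formula for $\SL_2(\BZ)$}

Let $k(t)$ be even, holomorphic and of rapid decay in $|\mathrm{Im}\,t|\leqslant1$. By \cite[Theorem 1]{Kuz}, for $m,n\geqslant1$,
\begin{multline}\label{2eq: Kuz}
\sum_j\omega_jk(t_j)\lambda_j(m)\lambda_j(n)+\frac1\pi\int_\BR\frac{k(t)\lambda(m,t)\lambda(n,t)}{|\zeta(1+2it)|^2}\nd t\\
=\frac{1_{m=n}}{\pi^2}\int_\BR k(t)t\tanh(\pi t)\nd t+\sum_{c\geqslant1}\frac{S(m,n;c)}cH_k\Big(\frac{4\pi\sqrt{mn}}c\Big).
\end{multline}
Here, by the Mehler--Sonine formula (see \cite[\S3.2]{Qi}),
\begin{equation}\label{2eq: Bessel}
\begin{split}
H_k(x)&=\frac{2i}\pi\int_\BR\frac{J_{2it}(x)k(t)t}{\cosh\pi t}\nd t\\
&=\frac2{\pi^2}\int_\BR\cos(x\cosh r)\int_\BR k(t)t\tanh(\pi t)\cos(2tr)\nd t\nd r.
\end{split}
\end{equation}

\subsection{Polynomials}

Let $p$ be a real polynomial of degree at most $D$, and let $I'\subset I$ be cubes with sides $r'$ and $r$. The following hold with constants depending only on $D$ and the dimension. By \cite[Propositions 2.1, 2.2]{SW}, for $p\neq0$,
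\begin{equation}\label{2eq: vdC}
\vol\big\{x\in I:|p(x)|\leqslant\epsilon\sup\nolimits_I|p|\big\}\ll\epsilon^{1/D}\vol I,\qquad\int_Ie(p)\ll\frac{\vol I}{(\osc_Ip)^{1/D}}.
\end{equation}
By equivalence of norms, for multi-indices $\alpha\ne0$,
\begin{equation}\label{2eq: Remez}
\sup\nolimits_I|\partial^\alpha p|\ll r^{-|\alpha|}\osc_Ip,\qquad\sup\nolimits_I|p|\ll(r/r')^D\sup\nolimits_{I'}|p|.
\end{equation}

\subsection{Unipotent Averages}

Let $\RG=\SL_3(\BR)$, which we identify with $\mathrm{PGL}_3(\BR)$. Let $\Gamma=\SL_3(\BZ)$ and $\CX=\Gamma\backslash\RG$, with $\vol\CX=1$. A left-invariant Riemannian metric on $\RG$ induces a metric on $\CX$. The image of $\{g\in\SL_3(\BR):\|g\|\leqslant H\}$ in $\CX$ is denoted by $\CX_H$. On $\CX_H$ the injectivity radius is $\gg H^{-3}$.

Let $\RN$, $\RA$, $\overline\RN$ be the upper unipotent, positive diagonal, and lower unipotent subgroups, and $[\RN]=\RN(\BZ)\backslash\RN$. Let $E_{ij}$ be the elementary matrices and $\su_{ij}(s)=1+sE_{ij}$. We write $\pi(g)$ for right translation and $\|\cdot\|$ for the norm of $L^2(\CX)$. Put
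\[
z(x)=\su_{31}(x),\qquad\CA_K=\frac1{2K}\int_{-K}^K\pi(z(x))\nd x.
\]

\begin{lem}\label{lem: mixing}
If $\psi:\CX\to[0,1]$ has Lipschitz constant at most $B\geqslant1$, and $K\geqslant2$, then $\|\CA_K\psi-\int\psi\|^2\ll B^2K^{-1}\log^2K$.
\end{lem}

\begin{proof}
A unitary representation of $\RG$ without invariant vectors is tempered on the subgroup $\SL_2(\BR)$ in the coordinates $1,3$ \cite[Ch.~V, \S3]{HT}. By \cite{CHH}, matrix coefficients of unit weight vectors at $z(x)$ are therefore $\ll(1+|x|)^{-1}\log(2+|x|)$. The norms of the weight components of $\psi-\int\psi$ have sum $O(B)$. Now open the square and integrate.
\end{proof}

\subsection{Maass Forms for $\SL_3(\BZ)$ and the Kirillov Model}

We use the Rankin--Selberg bounds (see \cite[\S2.5]{Qi})
\begin{equation}\label{2eq: RS}
\sum_{d^2n\leqslant X}|A(d,n)|^2\ll X,\qquad\sum_{d\leqslant X}\sum_{n\leqslant Y}|A(d,n)|^2\ll(XY)^{1+\ve}.
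\end{equation}
Let $\pi_\phi$ be the space of smooth vectors in the irreducible subrepresentation of $L^2(\CX)$ generated by $\phi$. For $\varphi\in\pi_\phi$ put $W_\varphi(g)=\int_{[\RN]}\varphi(\sn g)e(-\sn_{12}-\sn_{23})\nd\sn$. In this subsection $\GL_2$ sits in the upper left corner, and $\RN_2$ is its upper unipotent subgroup. We quote three standard facts. First \cite[\S6.2]{Gol},
\begin{equation}\label{2eq: Fourier}
\varphi(g)=\sum_{\gamma\in\RN_2(\BZ)\backslash\SL_2(\BZ)}\sum_{d\geqslant1}\sum_{n\neq0}\frac{A(d,|n|)}{d|n|}W_\varphi(\diag(dn,d)\gamma g).
\end{equation}
Second, $\|\varphi\|^2$ is a constant multiple of $\int_{\RN_2\backslash\GL_2(\BR)}|W_\varphi|^2$ \cite{Bar}. Third, the restrictions of the $W_\varphi$ to $\GL_2(\BR)$ include all smooth functions with the same $\RN_2$-equivariance and compact support modulo $\RN_2$ \cite[Proposition 5]{Jac}.

Hence each $f\in C_c^\infty(\BR_+\times\BR_+\times\BR)$, extended by zero, determines $\varphi_f\in\pi_\phi$ by
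\begin{equation}\label{2eq: Kirillov}
W_{\varphi_f}\begin{pmatrix}m/x&0\\c&x\end{pmatrix}=f(m,x,c),\qquad\|\varphi_f\|^2=c_\phi\iiint|f|^2\frac{\mathrm dm\nd x\nd c}{m^2}.
\end{equation}
We identify $f$ with $\varphi_f$. By matrix multiplication, $\su_{23}(s)$ acts as multiplication by $e(sx)$, and $\diag(a_1,a_2,1)$ sends $f$ to $f(a_1a_2m,a_2x,a_1c)$.

\begin{lem}\label{lem: Lie}
There are polynomials $Q_i$ of degree at most $i$ in $m\partial_m,x\partial_x,c\partial_c$, depending only on $\phi$, such that the Lie algebra acts on $f$ by
\begin{gather*}
E_{12}=2\pi i\frac m{x^2}+c\partial_x,\qquad E_{21}=x\partial_c,\\
E_{31}=Q_1\partial_c+\frac xmQ_3,\qquad E_{32}=-\frac m{x^2}\partial_c+\frac1xQ_2-\frac cxE_{31}.
\end{gather*}
\end{lem}

\begin{proof}
The first two formulae come from matrix multiplication. Let $p_i$ denote various polynomials of degree at most $i$ in $E_{11},E_{22}$. The Casimir elements $\sum E_{ij}E_{ji}$ and $\sum E_{ij}E_{jk}E_{ki}$ act as scalars and have weight zero. In the order upper, diagonal, lower, and modulo terms beginning with $E_{13}$, they have the shapes
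\[
2E_{12}E_{21}+2E_{23}E_{32}+p_2,\qquad3E_{12}E_{23}E_{31}+E_{12}p_1E_{21}+E_{23}p_1E_{32}+p_3.
\]
The functional $\ell(\varphi)=W_\varphi(1)$ satisfies $\ell E_{12}=\ell E_{23}=2\pi i\ell$ and $\ell E_{13}=0$. Solving in turn, we find
\[
\ell E_{32}=\ell(-E_{21}+p_2),\qquad\ell E_{31}=\ell(p_1E_{21}+p_3).
\]
Let $b=\big(\begin{smallmatrix}y&0\\c&x\end{smallmatrix}\big)$ with $y=m/x$. Then $W_{Y\varphi}(b)=\ell((\mathrm{Ad}(b)Y)\pi(b)\varphi)$, and
\[
\mathrm{Ad}(b)E_{31}=y^{-1}E_{31},\qquad\mathrm{Ad}(b)E_{32}=x^{-1}E_{32}-c(xy)^{-1}E_{31}.
\]
The left derivatives of $W_\varphi(b)$ along $E_{11},E_{22},E_{21}$ are $y\partial_y$, $x\partial_x+c\partial_c$, $y\partial_c$. This gives the last two formulae.
\end{proof}

\begin{lem}\label{lem: restriction}
For all $\varphi\in\pi_\phi$ and $H\geqslant1$,
\begin{equation}\label{2eq: tight}
\int_{\CX\smallsetminus\CX_H}|\varphi|^2\ll\frac{\|\varphi\|^2}H,
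\end{equation}
\begin{equation}\label{2eq: restriction}
\int_{[\RN]}|\varphi|^2\ll\sum_Y\|Y\varphi\|^2,
\end{equation}
where $Y$ runs over the monomials of degree at most $2$ in $E_{11},E_{22},E_{32}$.
\end{lem}

\begin{proof}
Let $\mathrm P$ be the subgroup of $\SL_3(\BR)$ with last row $(0,0,1)$. Insert \eqref{2eq: Fourier}, apply Parseval's identity and unfold. After a change of variables, for $t_0>0$,
\begin{multline}\label{2eq: unfold}
\int_{t_0}^\infty\int_{\mathrm P(\BZ)\backslash\mathrm P}|\varphi(p\diag(t,t,1))|^2\nd p\frac{\mathrm dt}{t^3}\\
\ll\int_{\RN_2\backslash\GL_2(\BR)}\frac{|W_\varphi(b)|^2}{|\det b|}\sum_{d^2n\leqslant|\det b|/t_0^2}|A(d,n)|^2\nd b\ll\frac{\|\varphi\|^2}{t_0^2}.
\end{multline}
Average this over the $\mathrm{SO}(3)$-translates of $\varphi$. We see that the lattices $\BZ^3g$ having a nonzero vector of length at most $\epsilon=t_0^{-2/3}$ carry mass $O(\epsilon^3\|\varphi\|^2)$. All other lattices lie in $\CX_{O(\epsilon^{-2})}$, which proves \eqref{2eq: tight}.

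Apply \eqref{2eq: unfold} to the dual form and use the outer automorphism of $\RG$. It follows that the integral of $|\varphi|^2$ over a fixed compact subset of the connected parabolic group $\{g_{21}=g_{31}=0\}^\circ$ is $O(\|\varphi\|^2)$. The set $\RN\RA\su_{32}(\BR)$ is open in this group. Sobolev's inequality in the three variables of $\RA\su_{32}(\BR)$ now gives \eqref{2eq: restriction}.
\end{proof}

\section{Equidistribution of Stable Vectors}

Put $E=E_{21}+E_{32}$ and $Z=E_{31}=E^2$. We call $\varphi\in\pi_\phi$ \emph{$L$-stable} if $\|\varphi\|\leqslant1$ and $\|E\varphi\|,\|Z\varphi\|\leqslant1/L$.

\begin{prop}\label{prop: equi}
There is an absolute constant $0<\beta_1\leqslant1$ with the following property. If $L\geqslant1$, $\varphi$ is $L$-stable, and $\psi:\CX\to[0,1]$ has Lipschitz constant at most $L^{\beta_1}$, then
\[
\int_\CX\psi|\varphi|^2\leqslant\int_\CX\psi+O(L^{-\beta_1}).
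\]
\end{prop}

In this section $t$ is large, and $\varphi$ is $L$-stable with $L$ at least a sufficiently large absolute power of $t$. Write $\nu=|\varphi|^2\mathrm dg$ and $a(t)=\diag(1/t,1,t)$. Conjugation by $a(t)$ multiplies $E_{ij}$ by $t^{i-j}$, so $\varphi_t=\pi(a(t)^{-1})\varphi$ is $L/t^2$-stable. By \eqref{2eq: tight} for $\varphi_t$,
\begin{equation}\label{3eq: tight}
\nu\{g:ga(t)\notin\CX_H\}\ll1/H.
\end{equation}
Give $\mathcal Z_t=\{1+yE+xZ:|y|\leqslant t,\,|x|\leqslant t^2\}$ the uniform probability measure. For $\zeta\in\mathcal Z_t$ we have $\|\pi(\zeta)\varphi-\varphi\|\ll t^2/L$.

Let $\CB_t(\varrho)$ be the set of $\sn a\bar\sn\in\RN\RA\overline\RN$ with
\[
|\sn_{12}|,|\sn_{23}|\leqslant\varrho/t,\qquad|\sn_{13}|\leqslant\varrho/t^2,\qquad|\log a_{ii}|,|\bar\sn_{21}|,|\bar\sn_{31}|,|\bar\sn_{32}|\leqslant\varrho.
\]
For $\varrho\leqslant1$ its volume is $\asymp\varrho^8t^{-4}$. Let $\Sigma_t$ be the part of $\CB_1(3)$ on which $|\bar\sn_{21}-\bar\sn_{32}|\leqslant2/t$.

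\subsection{Spreading a Box}

\begin{lem}\label{lem: spread}
If $ga(t)\in\CX_t$, then
\[
\int_{\CB_t(1)}|\varphi(gb)|^2\nd b\ll t^{-3}\int_{\Sigma_t}|\varphi_t(ga(t)\sigma)|^2\nd\sigma+t^{-4}.
\]
\end{lem}

\begin{proof}
The map $b\mapsto gb$ from $\CB_t(1)$ to $\CX$ has multiplicity $t^{O(1)}$. By stability we may therefore replace $\varphi(gb)$ by $\varphi(gb\zeta)$ and average over $\zeta\in\mathcal Z_t$, with error $O(t^{-4})$. We have $\CB_t(1)\zeta\subset a(t)\Sigma_ta(t)^{-1}$. A given point of $\RG$ lies in $\CB_t(1)\zeta$ only for a set of $(y,x)$ of measure $O(1)$, hence with probability $O(t^{-3})$.
\end{proof}

\subsection{Polynomial Drift}

\begin{lem}\label{lem: drift}
There is an absolute $0<\eta<1$ such that $\int_{\Sigma_t}|\varphi(g_0\sigma)|^2\nd\sigma\ll t^{-\eta}$ for all $g_0\in\CX_{t^\eta}$.
\end{lem}

\begin{proof}
Let $R=t^{\eta_1}$ and $H=t^\eta$, where $\eta_1\leqslant1/10$ is small and $\eta$ is much smaller. Cut $\Sigma_t$ into $H^{O(1)}$ pieces whose diameter is a small multiple of $H^{-3}$. Each piece injects into $\CX$ under $\sigma\mapsto g_0\sigma$. It is enough to prove $\nu(\Xi)\ll R^{-1/6}$ for the image $\Xi$ of a piece.

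The sets $\Xi\zeta^{-1}$ with $\zeta\in\mathcal Z_R$ lie in $\CX_{R^3}$. Partition $\CX_{R^3}$ into $R^{O(1)}$ cells $I$ of diameter at most $R^{-5}$, and discard those of mass zero. By stability and Cauchy's inequality,
\begin{equation}\label{3eq: pairs}
\nu(\Xi)^2\ll\frac1R+\sum_I\frac1{\nu(I)}\iint_{I\times I}\BP_\zeta(g\zeta\in\Xi,\ g'\zeta\in\Xi)\nd\nu(g)\nd\nu(g').
\end{equation}
Write $g'=gb$ with $b=1+O(R^{-5})$, and
\[
a(R)^{-1}bEb^{-1}a(R)=\lambda R^{-1}E+\Delta,
\]
where $\lambda\asymp1$ and the traceless matrix $\Delta$ is orthogonal to $E$.

Suppose first that $\|\Delta\|\geqslant R/t$. If $g\zeta=g_0\sigma$ and $g'\zeta=g_0\sigma'$ in $\CX$, with $\sigma,\sigma'$ in the piece, then $\sigma'=\sigma\zeta^{-1}b\zeta$ by the bound on the injectivity radius. For $\sigma=\sn a\bar\sn\in\Sigma_t$, the functional $\ell_\sigma(Y)=(\sigma Y\sigma^{-1})_{31}$ is bounded, and
\[
\ell_\sigma(Z)=a_{33}/a_{11}\asymp1,\qquad\ell_\sigma(E)=(\bar\sn_{32}-\bar\sn_{21})a_{33}/a_{11}\ll1/t.
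\]
Write $\zeta=a(R)\zeta_0a(R)^{-1}$ with $\zeta_0=1+yE+xZ\in\mathcal Z_1$, and put $p(y,x)=(\zeta_0^{-1}\Delta\zeta_0)_{31}$. Since $\zeta$ commutes with $E$,
\[
\ell_{\sigma'}(E)=\ell_\sigma(\zeta^{-1}bEb^{-1}\zeta)=\lambda\ell_\sigma(E)+R^2p(y,x)\ell_\sigma(Z)+O(R\|\Delta\|).
\]
Thus $p(y,x)\ll\|\Delta\|/R$. Now $p=(y^2-x,-y,1)\,\Delta\,(1,y,x)^{\mathsf T}$ is a cubic polynomial. Its coefficients at $x^2,y^3,xy,y^2,x,y,1$ are
\[
-\Delta_{13},\ \ \Delta_{12},\ \ -\Delta_{12}-\Delta_{23},\ \ \Delta_{11}-\Delta_{22},\ \ \Delta_{33}-\Delta_{11},\ \ \Delta_{32}-\Delta_{21},\ \ \Delta_{31}.
\]
One of these is $\gg\|\Delta\|$. By \eqref{2eq: vdC}, the probability in \eqref{3eq: pairs} is $O(R^{-1/3})$.

Suppose next that $\|\Delta\|<R/t$. Then $bEb^{-1}=\lambda E+O(R^3/t)$. Comparing the images and kernels of $bE^2b^{-1}$ and $E^2$, we see that the $\RN$-component of $b\in\RN\RA\overline\RN$ is $1+O(R^3/t)$. Hence $b\in\CB_{t'}(1)$ with $t'=t^{1/3}$. The $g$ with $ga(t')\notin\CX_R$ contribute $O(1/R)$ to \eqref{3eq: pairs}, by \eqref{3eq: tight}. For the other $g$, Lemma \ref{lem: spread} and $\|\varphi_{t'}\|\leqslant1$ give $\nu(g\CB_{t'}(1))\ll R^{O(1)}/t$. These contribute $R^{O(1)}/t\ll1/R$ in total, if $\eta_1$ is small enough.
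\end{proof}

\subsection{Proof of Proposition \ref{prop: equi}}

Let $t$ be a small fixed power of $L$, let $\epsilon=t^{-\eta/30}$, and define $\beta_1$ by $\epsilon=L^{-\beta_1}$. Put $\bar\psi=\CA_t\psi$ and $\Omega(s)=\{\bar\psi>\int\psi+s\}$. By stability,
\[
\nu(\psi)\leqslant\textstyle\int\psi+2\epsilon+\nu(\Omega(2\epsilon))+O(t/L).
\]
By Lemma \ref{lem: mixing}, $\vol\Omega(\epsilon)\ll\epsilon^{-4}t^{-1}\log^2t$.

Let $b=\sn a\bar\sn\in\CB_t(\varrho)$ and $|x|\leqslant t$. Then $bz(x)=z(x')b'$, where $x'=xa_{33}/a_{11}$ and $b'=z(-x')\sn z(x')a\bar\sn=1+O(\varrho)$. Hence $\bar\psi(gb)-\bar\psi(g)\ll\varrho/\epsilon$. Take $\varrho$ to be a small multiple of $\epsilon^2$.

Let $\Omega'$ be the set of $g\in\Omega(2\epsilon)$ with $ga(t)\in\CX_{t^{\eta/2}}$. By \eqref{3eq: tight} the rest of $\Omega(2\epsilon)$ has mass $O(\epsilon)$. If $gb\in\Omega'$ with $b\in\CB_t(\varrho)$, then $g\in\Omega(\epsilon)$ and $ga(t)\in\CX_{t^\eta}$. Integrate $|\varphi(gb)|^2$ over all such pairs $(g,b)$. By Lemma \ref{lem: spread}, and Lemma \ref{lem: drift} for $\varphi_t$,
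\[
\varrho^8t^{-4}\nu(\Omega')\ll t^{-3-\eta}\vol\Omega(\epsilon).
\]
So $\nu(\Omega')\ll\epsilon^{-20}t^{-\eta}\log^2t\ll\epsilon$. \qed

\section{Analysis for the Wave Packets}

From now on $U$ is a parameter with $T^{1/2}\lee U\lee T^{1/2}$, and $\beta=\beta_1/200$.

\begin{defn}
A \emph{packet} is a sum of $O(1)$ functions
\[
f(m,x,c)=U^{3/4}F_1\Big(\frac m{U^3}\Big)F_2\Big(\frac{x-U}{\sqrt U}\Big)F_3\Big(\frac cU\Big).
\]
Here each $F_i(s)$ is smooth and supported in $|s|\lee1$, it and each of its derivatives is $\lee1$, and $F_1$ is supported on positive $s\gee1$.
\end{defn}

By \eqref{2eq: Kirillov}, a packet has norm $\lee1$. By Lemma \ref{lem: Lie}, the operators
\begin{equation}\label{4eq: operators}
E_{11},\quad E_{21},\quad E_{32},\quad\sqrt UE_{31},\quad E_{22}/\sqrt U,\quad(E_{23}-2\pi iU)/\sqrt U
\end{equation}
send packets to packets.

Let $\mathrm Q\cong\SL_2(\BR)\ltimes\BR^2$ be the subgroup of $\RG$ with first row $(1,0,0)$. Let $\mathrm B$ be the group of lower triangular matrices with diagonal $(t^{-2},t,t)$, $t>0$. For a function $\Phi$ on $\CX$ and $0<\epsilon\leqslant1$, put
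\[
\Phi^*_\epsilon(g)=\sup_p|\Phi(gp)-e(Up_{23})\Phi(g)|,
\]
where $p\in\mathrm Q$ is subject to $|p_{23}|,|p_{33}-1|\leqslant\epsilon/\sqrt U$ and $|p_{21}|,|p_{31}|,|p_{32}|\leqslant\epsilon$.

\begin{defn}
A vector $\Phi\in\pi_\phi$ is \emph{tame} if
\begin{enumerate}
\item[(T1)] $\|\Phi\|\lee1$ and $\|Z\Phi\|\lee U^{-1/2}$;
\item[(T2)] $\|\Phi_\epsilon^*\|\lee\epsilon$ for $0<\epsilon\leqslant1$;
\item[(T3)] $\int\psi|\Phi|^2\lee\int\psi+U^{-10\beta}$ for every $\psi:\CX\to[0,1]$ with Lipschitz constant at most $U^{10\beta}$.
\end{enumerate}
\end{defn}

These conditions are bounds for seminorms, so an average of uniformly tame vectors is tame.

\begin{prop}\label{prop: tame}
If $f$ is a packet and $b\in\mathrm B$ has $\|b\|\lee1$, then $\pi(b)\varphi_f$ is tame.
\end{prop}

\begin{proof}
Condition (T1) follows from \eqref{4eq: operators}, as $\mathrm B$ normalizes $\BR Z$.

For (T2), let $p$ be as in the definition of $\Phi_\epsilon^*$. Conjugation by $b$ does not change $p_{23}$, and
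\[
b^{-1}pb=p(s):=\bar\sn(s_3,s_4,s_5)\diag\big(1,e^{s_2/\sqrt U},e^{-s_2/\sqrt U}\big)\su_{23}(s_1/\sqrt U),
\]
where $\bar\sn\in\overline\RN$ has entries $s_3,s_4,s_5$. Here $|s|\lee\epsilon$ and $\sqrt Us_1-Up_{23}\lee\epsilon$. For $|s|\lee1$, every $s$-derivative of $e(-\sqrt Us_1)\pi(p(s))f$ is the translate of a packet by $\bar\sn$, and so has norm $\lee1$. By Sobolev's inequality in $s$, the function
\[
g\mapsto\sup_{|s|\lee1}\big|\nabla_s\big(e(-\sqrt Us_1)\varphi_f(gp(s))\big)\big|
\]
has norm $\lee1$. The mean value theorem gives (T2).

For (T3) we may take $b=1$, provided we allow Lipschitz constants $\lee U^{10\beta}$. We may also assume that $f$ is a single product. Put $R=U^{1/10}$ and $\langle f\rangle=\int\psi|\varphi_f|^2$. This is a positive quadratic form bounded by $\|f\|^2$, and
\begin{equation}\label{4eq: translate}
\langle\pi(g)f\rangle-\langle f\rangle\lee U^{10\beta}\,\mathrm{dist}(1,g)\|f\|^2.
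\end{equation}
If $\xi$ denotes the coordinate $m$ or $x$, and $k\in C_c^\infty(\BR)$, then Plancherel's theorem gives
\begin{equation}\label{4eq: Plancherel}
\int\langle k(\xi-\xi_0)f\rangle\nd\xi_0=\int|\hat k(s)|^2\langle e(s\xi)f\rangle\nd s.
\end{equation}
Both formulae hold for all test functions $f$. We use them to replace the packet by stable vectors. Fix a real $\eta\in C_c^\infty(-1,1)$ with $\int\eta^2=1$. Below, $\approx$ denotes equality up to an error $\lee U^{10\beta}/R\leqslant U^{-10\beta}$.

\emph{Narrowing in $m$.} By Lemma \ref{lem: Lie}, $\|(E_{12}-2\pi im/U^2)(e(sm)f)\|\lee\sqrt U$ uniformly in $s$. Integrating, we get $\|e(sm)f-\pi(\su_{12}(sU^2))f\|\lee|s|U^{5/2}$. Apply \eqref{4eq: Plancherel} with $k(m)=(R/U^3)^{1/2}\eta(Rm/U^3)$, for which $\int|\hat k(s)|^2|s|\nd s\ll R/U^3$. With \eqref{4eq: translate} this gives
\[
\langle f\rangle\approx\int\langle f_\lambda\rangle\nd\lambda,\qquad f_\lambda=\sqrt R\,\eta\big(R(m/U^3-\lambda)\big)f.
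\]
Only $1\lee\lambda\lee1$ occurs, and $\|f_\lambda\|\lee1$.

\emph{Widening in $x$.} Write $f_\lambda=f_1(m,c)f_2(x)$, and let $|x_0|\leqslant U/R$. The translate of $f_\lambda$ by $\diag(\mu,1/\mu,1)$, with $\mu=1+x_0/U$, is $f_1(m,\mu c)f_2(x/\mu)$. It differs from $f_1f_2(x-x_0)$ by $\lee1/R$ in norm. So $\langle f_\lambda\rangle\approx\langle f_1f_2(x-x_0)\rangle$. Integrate this against $k(x_0)^2$, where now $k(x)=(R/U)^{1/2}\eta(Rx/U)$. Since $f_2$ has width $\lee\sqrt U$, we may replace $k(x_0)$ by $k(x-U)$ inside the form, with error $\lee R/\sqrt U$. Then use \eqref{4eq: Plancherel} with the window $f_2$, and \eqref{4eq: translate} with $g=\su_{23}(s)$:
\[
\langle f_\lambda\rangle\approx\int\langle f_2(x-x_0)f_1k(x-U)\rangle\nd x_0\approx\langle f^\natural\rangle,\qquad f^\natural=\|f_2\|_{L^2(\BR)}f_1k(x-U).
\]

\emph{Stability.} We have $\|f^\natural\|\lee1$. On the support of $f^\natural$, both $m/U^3-\lambda$ and $x/U-1$ are $\lee1/R$. Each of $m\partial_m,x\partial_x,c\partial_c$ costs a factor $\lee R$, and $\partial_c$ costs $\lee1/U$. Lemma \ref{lem: Lie} gives $\|Zf^\natural\|\lee R/U$. It also gives
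\[
(\lambda E_{21}+E_{32})f^\natural=\Big(\Big(\lambda x-\frac m{x^2}\Big)\partial_c+\frac1xQ_2-\frac cxZ\Big)f^\natural,
\]
which has norm $\lee1/R$. So the translate of $f^\natural$ by $\diag(\lambda,1,1)$ is $R$-stable after division by a factor $\lee1$. As $R^{\beta_1}=U^{20\beta}$, Proposition \ref{prop: equi} yields $\langle f^\natural\rangle\lee\int\psi+U^{-10\beta}$.
\end{proof}

\section{Cancellation along a Nonlinear Shear}\label{sec: shear}

In this section $\SL_2(\BR)$ sits in the lower right corner of $\RG$. If the lower right $2\times2$ block of $g$ has positive determinant, let $g^\flat\in\SL_2(\BR)$ be that block divided by the square root of its determinant. Then $(gp)^\flat=g^\flat p^\flat$ for $p\in\mathrm Q$, and $z(x)^\flat=1$. Fix a real $s_0$ with $1\lee|s_0|\lee1$. On $\RN\RA\overline\RN$ define
\begin{equation}\label{5eq: kappa}
\begin{gathered}
\ell^\pm(g)=(g^\flat)^{-1}\begin{pmatrix}1&\pm s_0(g^\flat_{22})^{-4}\\0&1\end{pmatrix}g^\flat,\\
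\kappa^\pm(g)=g\,\ell^\pm(g),\qquad S^\pm(g)=\mp2s_0(g_{22}^\flat)^{-2}.
\end{gathered}
\end{equation}
The maps $\kappa^\pm$ preserve $g^\flat_{22}$ and are mutually inverse. They also preserve Haar measure. Indeed, write $g=\su_{12}(\cdot)\su_{13}(\cdot)\diag(t^{-2},t,t)g^\flat\bar u$ with $\bar u$ in the unipotent radical of $\mathrm Q$. Then $\kappa^\pm$ translates $g^\flat$ within its left unipotent coset and changes $\bar u$ by a unimodular linear map.

\begin{prop}\label{prop: shear}
There is an absolute $c_0>0$ with the following property. Let $\Phi_1,\Phi_2$ be tame, and let $\varpi$ be a $C^1$ function supported in a fixed compact subset of $\RN\RA\overline\RN$. Then
\[
\int_\RG\varpi(g)e(US^+(g))\Phi_2(\kappa^+(g))\overline{\Phi_1(g)}\nd g\lee U^{-c_0}\|\varpi\|_{C^1}.
\]
\end{prop}

We fix the following parameters, in this order:
\begin{equation}\label{5eq: parameters}
\begin{gathered}
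D_0=\lceil2/\beta\rceil,\qquad A_0=6(D_0+1)^8+1,\qquad D=300(A_0+2),\\
D_1=20D,\qquad l=3D^2+1,\qquad K=U^{1/(10D)}.
\end{gathered}
\end{equation}
In this section $c$ denotes various positive absolute constants.

\subsection{Shears of the Plane}

For column vectors put $[w,w']=w_1w_2'-w_2w_1'$ and $e_2=(0,1)^{\mathsf T}$. For a nonzero row vector $\mu$ put $\mu^\perp=(\mu_2,-\mu_1)^{\mathsf T}$ and
\[
\sK^t_\mu(w)=w+t(\mu w)^{-3}\mu^\perp,\qquad\mathsf S_\mu^t(w)=-2t(\mu w)^{-2}.
\]
Then $\sK_\mu^t$ is the Hamiltonian flow of a constant multiple of $(\mu w)^{-2}$, and $h\sK^t_{\mu h}(w)=\sK_\mu^t(hw)$ for $h\in\SL_2(\BR)$. We also have
\begin{equation}\label{5eq: contact}
\mathrm d\mathsf S+[\mathrm d\sK,\sK]=[\mathrm dw,w].
\end{equation}
It suffices to check this for $\mu=(0,1)$, where it is immediate. The identity \eqref{5eq: contact} persists under composition, if the phases are added along the orbit.

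Let $\epsilon_i=(-1)^{i-1}$ and $\epsilon_i'=\epsilon_i\operatorname{sgn}s_0$. For $\bmu=(\mu_1,\dots,\mu_l)\in(\BR^2)^l$ put
\[
\sK_\bmu=\sK_{\mu_l}^{\epsilon_l'}\circ\dots\circ\sK_{\mu_1}^{\epsilon_1'}.
\]
Let $\mathsf S_\bmu$ be its phase, and let $\mathsf J(\bmu)$ be its jet of order $D$ at $e_2$. The map $\mathsf J$ is rational. What matters below is that its rank grows faster than $D$.

\begin{lem}\label{lem: rank}
Some minor $\mathsf M$ of order $D^2/2$ of the Jacobian of $\mathsf J$ is not identically zero.
\end{lem}

\begin{proof}
We have $\sK_\mu^{\mp1}\circ\sK_{\lambda\mu}^{\pm1}=\sK_\mu^{\pm(\lambda^{-2}-1)}$. So two consecutive factors can produce any $\sK_\mu^t$ with $|t|<1$. Six consecutive factors can therefore produce
\[
\sK_{(0,1)}^{-t}\circ\sK^s_{(a,1)}\circ\sK^t_{(0,1)},\qquad|a|,|s|,|t|<1.
\]
As a function of $s$, this is the flow of a constant multiple of the Hamiltonian
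\[
w_2^{-2}\big(1+a\,w_1/w_2+at\,w_2^{-4}\big)^{-2}.
\]
The $(D+1)$-jets at $e_2$ of these Hamiltonians span all $(D+1)$-jets. Indeed, $(a,at)$ covers an open set. So by analyticity a linear functional that kills them also kills the Taylor coefficients $w_2^{-2}(w_1/w_2)^iw_2^{-4k}$ for all $i,k\geqslant0$, and $(w_1/w_2,w_2^{-4})$ is a coordinate system at $e_2$.

The $D$-jets of the corresponding vector fields thus span a space of dimension $\binom{D+3}2-1\geqslant D^2/2$. Choose $D^2/2$ independent ones, compose their flows with times $s_1,s_2,\dots$, and take $\mu_l=(0,1)$. At $s_1=s_2=\dots=0$, the derivative of $\mathsf J$ in these times has rank $D^2/2$.
\end{proof}

\subsection{Passage to Long Words}

Use standard coordinates on $\RN\RA\overline\RN\cong\BR^8$. By a partition of unity with $\lee1$ terms, we may suppose that $\varpi$ is supported in the middle half of a cube $\CD^+$ of side $\gee1$, and that $\CD^+$ and $\CD^-=\kappa^+(\CD^+)$ inject into $\CX$. We regard both as subsets of $\CX$. We normalize so that $|\varpi|\leqslant1$, $\|\varpi\|_{C^1}\lee1$ and $\|\Phi_i\|\leqslant1$.

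Put $\varpi^+=\varpi$ and $\varpi^-=\overline\varpi\circ\kappa^-$. Define $\CE^\pm\Phi=\varpi^\pm e(US^\pm)\,\Phi\circ\kappa^\pm$ on $\CD^\pm$, and $\CE^\pm\Phi=0$ elsewhere. These are mutually adjoint contractions of $L^2(\CX)$, and we must bound $\langle\CE^+\Phi_2,\Phi_1\rangle$.

Write $\CA=\CA_K$, $\Phi=\Phi_2$ and $\mathcal L=\CA\CE^+\CA$. By (T1), $\|\CA\Phi_i-\Phi_i\|\ll U^{-1/4}$. Hence $|\langle\CE^+\Phi,\Phi_1\rangle|\leqslant\|\mathcal L\Phi\|+O(U^{-1/4})$. As $l$ is odd, the spectral theorem gives
\begin{equation}\label{5eq: Holder}
\|\mathcal L\Phi\|^{l+1}\leqslant\langle(\mathcal L^*\mathcal L)^{(l+1)/2}\Phi,\Phi\rangle=\langle\mathcal W\Phi,\CE^+\Phi\rangle+O(U^{-1/4}),
\end{equation}
where $\mathcal W=\CA^2\CE^{\epsilon_1}\CA^2\CE^{\epsilon_2}\cdots\CA^2\CE^{\epsilon_l}$. It remains to prove
\begin{equation}\label{5eq: goal}
\langle\mathcal W\Phi,\CE^+\Phi\rangle\lee U^{-c}.
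\end{equation}

Let $x_1,\dots,x_l$ be independent random variables with $\CA^2=\BE\,\pi(z(x_i))$. We call $\bx=(x_1,\dots,x_l)$ a \emph{word}. For $g_0=g\in\CD^+$, define its \emph{path} by
\[
y_i=\gamma_ig_{i-1}z(x_i)\in\CD^{\epsilon_i},\qquad g_i=\kappa^{\epsilon_i}(y_i).
\]
Here $\gamma_i\in\Gamma$ is unique if it exists; otherwise the path dies. We have
\[
g_i=\gamma_i\cdots\gamma_1\,g\,p_i,\qquad p_i=z(x_1)\ell^{\epsilon_1}(y_1)\cdots z(x_i)\ell^{\epsilon_i}(y_i)\in\mathrm Q.
\]
Put $p_\bx=p_l$, $w_\bx=p_l^\flat e_2$, $S_\bx=\sum_iS^{\epsilon_i}(y_i)$ and $\varpi_\bx=\prod_i\varpi^{\epsilon_i}(y_i)$, with $\varpi_\bx=0$ if the path dies. Then
\begin{equation}\label{5eq: W}
\mathcal W\Phi(g)=\BE\,\varpi_\bx(g)e(US_\bx(g))\Phi(gp_\bx(g)).
\end{equation}
For fixed $\bx$, each map $g\mapsto g_i$ is injective and measure-preserving on its domain. We refer to this as \emph{stationarity}.

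Let $\mu_i$ be $|s_0|^{-1/2}$ times the bottom row of $(\gamma_i\cdots\gamma_1g)^\flat=y_i^\flat(p_{i-1}^\flat)^{-1}$. By \eqref{5eq: kappa}, $p_i^\flat e_2=\sK_{\mu_i}^{\epsilon_i'}(p_{i-1}^\flat e_2)$. Replacing $g$ by $gh$, with $h\in\SL_2(\BR)$ near $1$ and the $\gamma_i$ fixed, replaces $\mu_i$ by $\mu_ih$. Therefore, with $\bmu$ computed at $g$,
\begin{equation}\label{5eq: equivariance}
h\,w_\bx(gh)=\sK_\bmu(he_2),\qquad S_\bx(gh)=\mathsf S_\bmu(he_2).
\end{equation}

Next we see how a path depends on $g$. Since $\mathrm Q=\SL_2\ltimes\BR^2$ and the large factors $z(x_i)$ lie in $\BR^2$, the powers of $K$ that occur do not grow with $l$. Precisely, $\|p_i^\flat\|\lee1$ and $\|p_i^{\pm1}\|\lee K$, so $\|\gamma_i\cdots\gamma_1\|\lee K$. Keep the $\gamma_i$ fixed and move $g$ by a complex amount of size $r\leqslant K^{-2}$. The matrices $(\gamma_i\cdots\gamma_1g)^\flat$ are $\lee1$ and move by $\lee Kr$. All of $\ell^{\epsilon_i}(y_i)$, $w_\bx$, $S_\bx$ are rational in these matrices, with denominators powers of the $(y_i^\flat)_{22}\asymp1$. So they are holomorphic and $\lee1$, and they move by $\lee Kr$. Hence $p_i$ and $p_{i-1}z(x_i)$ move by $\lee K^2r$, and $y_i$ moves by $\lee K^3r$.

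Partition $\CD^+$ into cubes $I_0$ of side $\asymp K^{-5}$. Call $\bx$ \emph{admissible} for $I_0$ if $\varpi_\bx$ does not vanish identically on $I_0$. For such a word we have shown the following.
\begin{enumerate}
\item[(W1)] The path survives on all of $I_0$, with the same $\gamma_i$. On $I_0$, $\varpi_\bx$ varies by $\lee K^{-2}$ and $p_\bx$ varies by $\lee K^{-3}$.
\item[(W2)] The functions $w_\bx$ and $S_\bx$ are holomorphic and $\lee1$ on a complex neighbourhood of $I_0$ of radius $\asymp K^{-2}$.
\end{enumerate}
A function as in (W2) agrees on $I_0$ with its Taylor polynomial of degree $D_1$ up to $O(U^{-5})$, together with its derivatives of order at most $D$. So \eqref{2eq: vdC} and \eqref{2eq: Remez} apply to such functions with negligible errors.

\subsection{Words Are Rarely Close on a Large Cube}

\begin{lem}\label{lem: regular}
For each $I_0$ there is a set of admissible words, called \emph{regular}, such that
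\begin{equation}\label{5eq: irregular}
\sum_{I_0}\vol(I_0)\,\BP(\bx\text{ is admissible but not regular})\lee U^{-c},
\end{equation}
and such that, for each regular $\bx$,
\begin{equation}\label{5eq: top}
\BP\big(\bx'\text{ is regular and }\sup\nolimits_{I_0}|w_\bx-w_{\bx'}|\leqslant U^{-3/4}\big)\leqslant U^{-A_0-2}.
\end{equation}
\end{lem}

\begin{proof}
Put $\varrho=K^{-1/10}$ and tile $\BR^2$ by squares of side $\varrho$. Consider the set of $y\in\CD^\pm$ for which the bottom row of $y^\flat$ lies in a given square. Its indicator has a majorant $\psi$ with $\int\psi\lee\varrho^2$ and Lipschitz constant $1/\varrho$. Only $\lee\varrho^{-2}$ squares occur. Call $g\in\CX$ \emph{bad} if $\CA^2\psi(g)>\int\psi+\varrho^2$ for one of these $\psi$. By Lemma \ref{lem: mixing}, the bad set has volume $\lee K^{-1}\varrho^{-8}=K^{-1/5}$.

By stationarity and averaging, we may choose a point $g_*$ in each $I_0$ so that
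\[
\sum_{I_0}\vol(I_0)\,\BP(\text{some $g_i$ on the path from $g_*$ is bad})\lee K^{-1/5}.
\]
Discard these words, and compute $\bmu$ at $g_*$. The matrix $p_{i-1}^\flat$ is $\lee1$ and is determined by $x_1,\dots,x_{i-1}$. If $g_{i-1}$ is not bad, the conditional probability that the path continues with $\mu_i$ in a given $\varrho$-square is therefore $\lee\varrho^2$. So the remaining words have $\bmu$ in any given $\varrho$-cube of $\BR^{2l}$ with probability $\lee\varrho^{2l}$. On the cubes that occur, $\bmu$, $\mathsf J$, $\mathsf M$ and their first derivatives are $\lee1$.

Discard also the words with $|\mathsf M(\bmu)|<\varrho^{1/2}$. On their cubes the numerator of $\mathsf M$, which is a fixed nonzero polynomial, is $\lee\varrho^{1/2}$. By \eqref{2eq: vdC} these words have probability $\lee U^{-c}$. The admissible words that remain are the regular ones, and \eqref{5eq: irregular} holds.

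Let $\bx'$ be as in \eqref{5eq: top}. By \eqref{2eq: Remez} and \eqref{5eq: equivariance},
\[
|\mathsf J(\bmu')-\mathsf J(\bmu)|\lee U^{-3/4}K^{5D}=U^{-1/4}.
\]
On the whole $\varrho$-cube of $\bmu'$ we then have $|\mathsf J-\mathsf J(\bmu)|\lee\varrho$ and $|\mathsf M|\geqslant\varrho^{1/2}/2$. Fix the variables not involved in the minor, and change the other $D^2/2$ variables to the corresponding components of $\mathsf J$. By B\'ezout's theorem this change has bounded multiplicity where $\mathsf M\ne0$. So the union of these cubes has volume $\lee\varrho^{(D^2-1)/2}$. The probability in question is thus $\lee U^{-(D^2-1)/(200D)}$, and so at most $U^{-D/300}=U^{-A_0-2}$.
\end{proof}

\subsection{Choice of a Scale}

Fix $I_0$. The \emph{label} of a regular word is the matrix $p_\bx(g_*)$ with its entries rounded to multiples of $K^{-3}$. There are at most $U$ labels. For a cube $I\subset I_0$ and regular words with the same label, put
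\[
d_I(\bx,\bx')=\sup\nolimits_I|w_\bx-w_{\bx'}|+\osc_I(S_\bx-S_{\bx'}).
\]
Put $d_I=\infty$ if the labels differ. Let $P_I(\bx,\rho)$ be the probability that $\bx'$ is regular and $d_I(\bx,\bx')\leqslant\rho$. We use the two precisions
\[
\rho=U^{-1+5\beta},\qquad\rho'=U^{-1+3\beta}.
\]

Subdivide $I_0$ repeatedly, $D_1$ times, each time cutting every side into $\lceil U^{\beta/D_1}\rceil$ equal parts. Each $g\in I_0$ lies in a chain $I_0\supset I_1\supset\dots\supset I_{D_1}$. The last cubes have side $\asymp K^{-5}U^{-\beta}$, which exceeds $U^{-2\beta}$. We say that a regular word $\bx$ \emph{splits} at $I_i$, where $i\geqslant1$, if
\[
P_{I_i}(\bx,\rho')\leqslant U^{-1/D_1}P_{I_i}(\bx,\rho).
\]

\begin{lem}\label{lem: split}
For each chain, the regular words that split at none of its cubes have probability at most $1/U$.
\end{lem}

\begin{proof}
By \eqref{2eq: Remez}, $d_{I_{i-1}}\ll U^\beta d_{I_i}+U^{-4}$. Hence $P_{I_i}(\bx,\rho')\leqslant P_{I_{i-1}}(\bx,\rho)$. If $\bx$ never splits, then \eqref{5eq: top} gives
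\[
P_{I_{D_1}}(\bx,\rho)\leqslant UP_{I_0}(\bx,\rho)\leqslant U^{-A_0-1}.
\]
On $I_{D_1}$, (W2) shows that $(w_\bx,S_\bx)$ is within $1/U$ of its Taylor polynomial of degree $D_0$. Rescale the cube to side $1$. The polynomial then has at most $3(D_0+1)^8$ coefficients, each $\lee1$. Round them to multiples of $1/U$, and record the label. This divides the regular words into at most $U^{A_0}$ sets of $d_{I_{D_1}}$-diameter at most $\rho$. Any such set that contains a non-splitting word has probability at most $U^{-A_0-1}$.
\end{proof}

For each cube $I=I_i$ with $i\geqslant1$, divide the regular words into \emph{cells} as follows. Rescale $I$ to side $1$ and take the polynomial of degree $D_1$ that approximates $(w_\bx,S_\bx)$, without the constant term of $S_\bx$. Round its coefficients to multiples of $\rho$, and record the label. Each cell $\CC$ has $d_I$-diameter $O(\rho)$. Its $\rho$-neighbourhood lies in the union $\CC^+$ of $O(1)$ adjacent cells, and $\sum_\CC\BP(\CC^+)\ll1$. A \emph{class} at $I$ consists of the words in one cell that split at $I$ but at no earlier cube containing $I$.

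\subsection{Oscillation within a Class}

For two words in the same class at $I$, define the relative phase
\[
\Theta_{\bx,\bx'}=S_\bx-S_{\bx'}+[w_\bx,w_{\bx'}].
\]

\begin{lem}\label{lem: phase}
On $I$ we have $U|\nabla\Theta_{\bx,\bx'}|\lee U^{7\beta}$. If $d_I(\bx,\bx')>\rho'$, then the mean of $e(U\Theta_{\bx,\bx'})$ over $I$, for Lebesgue measure, is $\lee U^{-\beta/D_1}$.
\end{lem}

\begin{proof}
Write $\Theta=\Theta_{\bx,\bx'}$, and let $r\geqslant U^{-2\beta}$ be the side of $I$. Since $[w_\bx,w_{\bx'}]=[w_\bx-w_{\bx'},w_{\bx'}]$, we have $\osc_I\Theta\lee\rho$. The first claim follows from \eqref{2eq: Remez}.

Fix $g\in I$. Let $(\sK,\mathsf S)$ and $(\sK',\mathsf S')$ be attached to the two words by \eqref{5eq: equivariance}. Then $\Theta(gh)$ is the value of $\mathsf S-\mathsf S'+[\sK,\sK']$ at $he_2$. By \eqref{5eq: contact},
\[
\mathrm d\big(\mathsf S-\mathsf S'+[\sK,\sK']\big)=[\mathrm d\sK+\mathrm d\sK',\sK'-\sK].
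\]
At $e_2$ the matrix $\mathrm d\sK$ is $\lee1$ and has determinant $1$, while $\mathrm d\sK'-\mathrm d\sK\lee\rho/r$. So $\mathrm d\sK+\mathrm d\sK'$ has an inverse that is $\lee1$. It follows that $|w_\bx(g)-w_{\bx'}(g)|\lee|\nabla\Theta(g)|$. Using the definition of $\Theta$ and \eqref{2eq: Remez}, we get
\[
d_I(\bx,\bx')\lee r^{-1}\osc_I\Theta+U^{-4}.
\]
If $d_I(\bx,\bx')>\rho'$, then $\osc_I(U\Theta)\gee Ur\rho'\geqslant U^\beta$, and \eqref{2eq: vdC} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop: shear}}

Let $g\in I_0$, and let $\bx'$ be admissible. If $\bx'$ belongs to a class $\CC_0$ of positive probability at a cube $I$ of the chain of $g$, put
\[
\sigma(g,\bx')=\big|\BE\big(\varpi_\bx(g)e(U\Theta_{\bx,\bx'}(g))\,\big|\,\bx\in\CC_0\big)\big|.
\]
Put $\sigma=1$ for the other admissible words, and $\sigma=0$ for inadmissible words.

For $\bx,\bx'\in\CC_0$, consider $p=p_{\bx'}(g)^{-1}p_\bx(g)$. The labels agree, so $p-1\lee K^{-2}$ by (W1). Moreover $p_{23}=[w_\bx,w_{\bx'}]\lee\rho$ and $p_{33}-1\lee\rho$. With $\Phi^*=\Phi^*_{1/K}$, this gives
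\[
\big|\Phi(gp_\bx)-e(U[w_\bx,w_{\bx'}])\Phi(gp_{\bx'})\big|\leqslant\Phi^*(gp_{\bx'}).
\]
Insert this into \eqref{5eq: W}, class by class, and average over $\bx'$ in the class:
\[
|\mathcal W\Phi(g)|\leqslant\BE\,1_{\bx'\text{ admissible}}\big(\sigma(g,\bx')|\Phi(gp_{\bx'})|+\Phi^*(gp_{\bx'})\big).
\]
Put $\psi_0(g)=\BE\,\sigma(g,\bx')^2\leqslant1$. By Cauchy's inequality, stationarity and (T2),
\begin{equation}\label{5eq: psi}
\langle\mathcal W\Phi,\CE^+\Phi\rangle\lee\Big(\int_{\CD^-}(\psi_0\circ\kappa^-)|\Phi|^2\Big)^{1/2}+\frac1K.
\end{equation}

We claim that $\int\psi_0\lee U^{-c}$. Haar and Lebesgue measure are comparable on $\CD^+$. Irregular and non-splitting words are covered by Lemmas \ref{lem: regular} and \ref{lem: split}. Now let $\CC_0$ be a class at $I$, contained in the cell $\CC$, and expand $\sigma^2$ as an average over $\bx,\bx''\in\CC_0$. The phase is $U$ times
\[
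\Theta_{\bx,\bx'}-\Theta_{\bx'',\bx'}=\Theta_{\bx,\bx''}+[w_\bx-w_{\bx''},w_{\bx'}-w_{\bx''}].
\]
The last bracket is $\lee\rho^2$ and may be dropped. By (W1) the weights may be frozen on $I$, with error $\lee K^{-2}$. Lemma \ref{lem: phase} treats the pairs with $d_I>\rho'$, and the splitting property bounds the probability of the other pairs. We obtain
\[
\frac1{\vol I}\int_I\BE\,1_{\bx'\in\CC_0}\sigma(g,\bx')^2\nd g\lee\big(U^{-\beta/D_1}+K^{-2}\big)\BP(\CC_0)+U^{-1/D_1}\BP(\CC^+).
\]
Summing over the cells, the cubes and the $D_1$ levels proves the claim.

On each last cube $I_{D_1}$ the classes do not depend on $g$. By Lemma \ref{lem: phase} and $\nabla\varpi_\bx\lee K^3$, the function $\psi_0$ has Lipschitz constant $\lee U^{7\beta}$ there. Let $\psi$ be the least nonnegative majorant of $\psi_0\circ\kappa^-$ on $\CX$ with Lipschitz constant $U^{10\beta}$. The $U^{-10\beta}$-neighbourhood of the boundaries of the sets $\kappa^+(I_{D_1})$ has volume $\lee U^{-8\beta}$. Outside it, $\psi$ exceeds $\psi_0\circ\kappa^-$ (extended by zero) by $\lee U^{-3\beta}$. Hence $\int\psi\lee U^{-c}$. Now (T3) and \eqref{5eq: psi} give \eqref{5eq: goal}, and \eqref{5eq: Holder} completes the proof. \qed

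\section{Mean Lindel\"of Hypothesis: Proof of Theorems \ref{thm: main} and \ref{thm: asymptotic}}

\subsection{Sketch}\label{sec: sketch}

We ignore factors $T^{O(\delta)}$. The Kuznetsov formula has a diagonal term of size $MT$. Its off-diagonal term is $MT$ times a sum of the shape
\[
\sum_{c,\alpha\asymp\sqrt T}\int_0^1e\Big(\frac{Tq}{\pi(c\theta+\alpha)}\Big)\tau_{c,\alpha}(\theta)\overline{\tau_{c,\alpha+q}(\theta)}\nd\theta,\qquad q\asymp1.
\]
The $\tau_{c,\alpha}$ are Fourier coefficients on $[\RN]$ of a vector in $\pi_\phi$. Cauchy's inequality bounds the sum by $1$, so any fixed power saving is enough. On a packet of frequency $\xi$, the multiplier $e(Tq/\pi x)$ acts as a translation by $\su_{23}(-Tq/\pi\xi^2)$, up to a phase and a change of profile. This is the shear $\kappa^+$, and Proposition \ref{prop: shear} supplies the saving.

\subsection{Initial Reductions}

We first deduce Theorem \ref{thm: main} from Theorem \ref{thm: asymptotic}. By subdivision it suffices to treat $M$ as in \eqref{1eq: parameters}. Let $T<t_j\leqslant T+M$. The two sums in the approximate functional equation \cite[Theorem 5.3]{IK} are complex conjugate, so
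\[
|L(s_j,\phi\times u_j)|\leqslant2\Big|\sum_{d,n}\frac{A(d,n)\lambda_j(n)}{(d^2n)^{s_j}}V_\iota(d^2n;t_j)\Big|.
\]
Here $\iota\in\{0,1\}$ is the parity of $u_j$, and, with $\gamma(s)$ the gamma factor of $\phi$,
\[
V_\iota(y;t)=\frac1{2\pi i}\int_{(3)}\frac{\gamma(1/2+\iota+2it+v)\gamma(1/2+\iota+v)}{\gamma(1/2+\iota+2it)\gamma(1/2+\iota)}e^{v^2}y^{-v}\frac{\mathrm dv}v.
\]
By \cite[Proposition 5.4]{IK}, the functions $(y\partial_y)^iV_\iota$ are bounded, and $V_\iota$ is negligible for $y\geqslant N_1/2$. So we may insert a smooth cutoff $V_0(y)$ supported in $[1/2,N_1]$.

Next move the contour to $\mathrm{Re}\,v=1/\log T$ and truncate it at $|\mathrm{Im}\,v|=\log T$. By Stirling's formula, $V_\iota(y;t_j)-V_\iota(y;T)$ is, up to a negligible error, an integral of $y^{-v}$ against a kernel of size $O(T^{-1/4})$. Split each of the weights $V_0(y)V_\iota(y;T)$ and $V_0(y)y^{-v}$ smoothly into two parts, supported in $[1/2,2N_0]$ and $[N_0,N_1]$. These weights do not depend on $t_j$. Theorem \ref{thm: asymptotic} applies to each part, with $\mathcal T(V)\geqslant0$ and with $\sum|a(d,n)|^2\ll\log T$ by \eqref{2eq: RS}. Theorem \ref{thm: main} now follows from Cauchy's inequality.

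It remains to prove Theorem \ref{thm: asymptotic}. Let $N=2N_0$ or $N=N_1$, according to the support of $V$. By \eqref{2eq: RS},
\begin{equation}\label{6eq: large d}
\sum_{d\asymp X}\sum_n|a(d,n)|^2\ll T^\ve/X.
\end{equation}

\subsection{Application of the Kuznetsov Trace Formula}

Put
\begin{align*}
\Upsilon(r)&=\frac2{\pi^2}\int_\BR h(t)t\tanh(\pi t)\cos(2tr)\nd t\\
&=\frac{4MT}{\pi\sqrt\pi}\mathrm{Re}\Big\{\Big(1+\frac{iM^2r}T\Big)e^{2iTr-M^2r^2}\Big\}+O_A\Big(\frac{T^{-A}}{1+r^2}\Big).
\end{align*}
Fix a real even $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. Let $\Upsilon_0(r)$ be the main term above times $\chi(Mr/\log T)$. The difference $\Upsilon-\Upsilon_0$ is negligible.

Apply \eqref{2eq: Kuz} with the test function $h(t)\cos(2t\log y)$, where $y^2=d^2m/(d'^2n)$. Multiply by $a(d,m)\overline{a(d',n)}$ and sum. The spectral side is $\mathcal S(V)+\mathcal T(V)$. The diagonal term is
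\[
\frac12\sum_{d,d',n}\Upsilon(\log(d/d'))a(d,n)\overline{a(d',n)}.
\]
The terms $d=d'$ give the main term of Theorem \ref{thm: asymptotic}. The others are negligible unless $|d-d'|\ll d\log T/M$, so they contribute $O(T^{1+\ve})$ by \eqref{6eq: large d}.

By \eqref{2eq: Bessel}, the Bessel integral attached to the modulus $k$ is
\begin{equation}\label{6eq: Bessel}
\int_\BR\Upsilon(r)\cos\Big(\frac{2\pi}k\Big(\frac{dm}{d'}e^r+\frac{d'n}de^{-r}\Big)\Big)\nd r.
\end{equation}
Shifting the first integral of \eqref{2eq: Bessel} to $\mathrm{Im}\,t=-3/8$ bounds it by $T^2(N/kdd')^{3/4}$. With Weil's bound, the terms $kdd'>T^{100}$ therefore contribute $O(1)$. In the other terms we replace $\Upsilon$ by $\Upsilon_0$. If $kdd'\geqslant30N/T$, the phases in \eqref{6eq: Bessel} have derivative at least $T$ in absolute value, and the integral is negligible by repeated partial integration. So we may insert the factor $\chi(Tkdd'/30N)^2$. Let $P$ be the resulting off-diagonal term.

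\subsection{Rearrangement of the Off-Diagonal Term}

What follows is a form of Luo's identity \cite{Luo} that keeps the sums over $d$ and $d'$. Let $v=(c,\alpha)\in\BZ^2$ be nonzero, let $d=\gcd(c,\alpha)$, and let $\gamma_v\in\SL_2(\BZ)$ have bottom row $v/d$. For $\theta\in\BR$ define
\[
x_v=c\theta+\alpha,\qquad F_d(\theta)=\sum_na(d,n)e(n\theta),\qquad\tau_v(\theta)=\frac d{|x_v|}F_d(\gamma_v\theta).
\]
The integral
\[
\mathcal I(v,v')=\int_{x_{v'}/x_v>0}\Upsilon_0\Big(\log\frac{x_{v'}}{x_v}\Big)\tau_v(\theta)\overline{\tau_{v'}(\theta)}\nd\theta
\]
is invariant under $(v,v')\mapsto(v\gamma,v'\gamma)$ for $\gamma\in\SL_2(\BZ)$, as the substitution $\theta\mapsto\gamma\theta$ shows.

The orbits of linearly independent pairs are represented by $v=(0,d)$ and $v'=d'(k,b)$, where $d,d'\geqslant1$, $k\neq0$, and $b$ is a reduced residue modulo $k$. For such a pair, the substitution $k\theta+b=de^r/d'$ gives
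\[
\mathcal I(v,v')=\frac1{|k|}\int_\BR\Upsilon_0(r)F_d\Big(\frac{de^r/d'-b}k\Big)\overline{F_{d'}\Big(\frac{\bar b-d'e^{-r}/d}k\Big)}\nd r.
\]
The sum over $b$ produces $S(m,n;|k|)$, and the two signs of $k$ produce twice the cosine in \eqref{6eq: Bessel}. Thus $P$ is half the sum of $\mathcal I(v,v')\chi(T\det(v,v')/30N)^2$ over all orbits.

The same orbits are represented by $v=(c,\alpha)$ and $v'=(c,\alpha+q)$, where $q\geqslant1$, $c\ne0$, and $\alpha$ runs modulo $c$. We fold the $\theta$-integral to $[0,1]$, so that $\alpha$ runs over $\BZ$. Write $x=c\theta+\alpha$. The symmetry $(v,v')\mapsto(-v',-v)$ shows that the part with $x<0$ is conjugate to the part with $x>0$. With $C_q=30N/(Tq)$, we obtain
\begin{equation}\label{6eq: P}
P=\mathrm{Re}\sum_{q\geqslant1}\sum_{c\neq0}\sum_{\alpha\in\BZ}\chi\Big(\frac c{C_q}\Big)^2\int_0^11_{x>0}\Upsilon_0\Big(\log\frac{x+q}x\Big)\tau_{c,\alpha}(\theta)\overline{\tau_{c,\alpha+q}(\theta)}\nd\theta.
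\end{equation}
Let $P(q,X)$ be the $q$-th term with a smooth dyadic cutoff to $x\asymp X$. It vanishes unless $2C_q\geqslant1$ and $q\ll X\log T/M$.

The link with $\pi_\phi$ is the following. For $w\in C_c^\infty(\BR_+)$ and $C>0$, let $\varphi[w]$ be the vector attached by \eqref{2eq: Kirillov} to $\sqrt m\,x^{-1}V(m)w(x)\chi(c/C)$. For $\sn=\su_{13}(u_1)\su_{23}(u_2)\su_{12}(\theta)$, the expansion \eqref{2eq: Fourier} becomes
\begin{equation}\label{6eq: link}
\varphi[w](\sn)=\sum_{(c,\alpha)\neq0}w(c\theta+\alpha)\chi(c/C)\tau_{c,\alpha}(\theta)e(cu_1+\alpha u_2).
\end{equation}
Indeed, $\diag(dn,d)\gamma_v\big(\begin{smallmatrix}1&\theta\\0&1\end{smallmatrix}\big)=\big(\begin{smallmatrix}1&n\gamma_v\theta\\0&1\end{smallmatrix}\big)\big(\begin{smallmatrix}d^2n/x&0\\c&x\end{smallmatrix}\big)$.

\subsection{The Non-Critical Ranges}

\begin{lem}\label{lem: mass}
For $X\geqslant1$ and $1\leqslant C\leqslant T$,
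\[
\sum_{0<|c|\leqslant C}\sum_{\alpha\in\BZ}\int_0^11_{x\asymp X}|\tau_{c,\alpha}(\theta)|^2\nd\theta\ll T^\ve\Big(\frac CX+\frac N{X^3}\Big).
\]
\end{lem}

\begin{proof}
Enlarge $C$ to $C+N/X^2$; the required bound is then $T^\ve C/X$. By a dyadic partition we may assume that $V$ is supported on $m\asymp N'$, with $N'\ll N$.

Suppose $N'\geqslant C$. By \eqref{6eq: link}, the sum is at most $\int_{[\RN]}|\varphi[w]|^2$ for a smooth majorant $w$ of the range $x\asymp X$. By \eqref{2eq: Kirillov}, $\|\varphi[w]\|^2\ll C/X$. By Lemma \ref{lem: Lie}, each application of $E_{11}$, $E_{22}$ or $E_{32}$ costs a factor
\[
\ll T^\ve\Big(1+\frac{N'}{X^2C}+\frac1X+\frac C{N'}\Big)\ll T^\ve.
\]
The bound follows from \eqref{2eq: restriction}.

Suppose $N'<C$. Write $(c,\alpha)=d(c_1,\alpha_1)$, so that $\gamma_v\theta\equiv\bar\alpha_1/c_1-d/(c_1x)$ modulo $1$. The sum is then at most
\[
\sum_d\sum_{0<|c_1|\leqslant C/d}\int_{|s|\ll d/(|c_1|X)}\sum_{b\bmod c_1}|F_d(b/c_1+s)|^2\nd s.
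\]
By orthogonality the inner sum is $\ll(|c_1|+N'/d^2)\sum_n|a(d,n)|^2$, and $|c_1|+N'/d^2\ll C/d$. The bound follows from \eqref{2eq: RS}.
\end{proof}

By Cauchy's inequality and Lemma \ref{lem: mass},
\[
\sum_q|P(q,X)|\ll MT^{1+\ve}\Big(\frac N{TX}+\frac N{MX^2}\Big).
\]
If $N=2N_0$, the sum of this over all dyadic $X\gg M/\log T$ is $O(MT^{1-\delta})$, and Theorem \ref{thm: asymptotic} follows. If $N=N_1$, the same is true of the sum over $X\geqslant T^{1/2+3\delta}$. We are left with the critical range
\begin{equation}\label{6eq: critical}
\operatorname{supp}V\subset[N_0,N_1],\qquad T^{1/2-2\delta}\leqslant X\leqslant T^{1/2+3\delta},\qquad q\leqslant T^{5\delta}.
\end{equation}

\subsection{Application of Proposition \ref{prop: shear} and Final Estimation}

Assume \eqref{6eq: critical}, and put $U=X$ and $C=C_q$. By \eqref{6eq: large d} we may add the terms $c=0$ to $P(q,X)$, at a cost $O(MT^{1+\ve}/U)$. We have $Tq^2/U^2\lee1$ and $Mq/U\lee1$. So the resulting sum is $MT$ times the sum, over $\Lambda=\pm Tq/\pi$, of expressions
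\[
J=\sum_{c,\alpha}\chi(c/C)^2\int_0^1\mathsf a(x)e(\Lambda/x)\tau_{c,\alpha}(\theta)\overline{\tau_{c,\alpha+q}(\theta)}\nd\theta.
\]
Here $\mathsf a$ is supported on $x\asymp U$ and satisfies $x^i\mathsf a^{(i)}(x)\lee1$.

Take a real $\eta\in C_c^\infty(-1,1)$ with $\int\eta^2=1$, and put
\[
w_\xi(x)=U^{1/4}\eta\Big(\sqrt U\log\frac x\xi\Big),\qquad\widetilde w_\xi(x)=w_\xi(x)\mathsf a(x)e\Big(\frac{\Lambda(x-\xi)^2}{x\xi^2}\Big).
\]
We have $\int w_\xi(x)^2\nd\xi/\xi=1$ and $1/x=2/\xi-x/\xi^2+(x-\xi)^2/(x\xi^2)$. Therefore
\[
\mathsf a(x)e(\Lambda/x)=\int e(2\Lambda/\xi)e(-\Lambda x/\xi^2)\widetilde w_\xi(x)w_\xi(x)\frac{\mathrm d\xi}\xi.
\]
Multiplication by $e(sx)$ is translation by $\su_{23}(s)$. So \eqref{6eq: link} and Parseval's identity give the exact formula
\begin{equation}\label{6eq: J}
J=\int_{\xi\asymp U}e\Big(\frac{2\Lambda}\xi\Big)\int_{[\RN]}\varphi[\widetilde w_\xi]\big(\sn\,\su_{23}(-\Lambda/\xi^2)\big)\overline{\varphi[w_\xi(\cdot-q)](\sn)}\,e(q\sn_{23})\nd\sn\frac{\mathrm d\xi}\xi.
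\end{equation}

We now thicken this to an integral over $\RG$. Put $a_\xi=\diag(1,\sqrt{U/\xi},\sqrt{\xi/U})$ and $s_0=-\Lambda/U^2$, so that $1\lee|s_0|\lee1$. The map $(\sn,\xi,b)\mapsto g=\sn a_\xi b$, with $b\in\mathrm B$, gives coordinates on $\RN\RA\overline\RN$, and $g_{22}^\flat=\sqrt{\xi/U}$. By \eqref{5eq: kappa},
\[
US^+(g)=2\Lambda/\xi,\qquad\kappa^+(g)=\sn\,\su_{23}(-\Lambda/\xi^2)a_\xi b'.
\]
Here $b'\in\mathrm B$ depends only on $(\xi,b)$, because $\ell^+(g)$ is independent of $\sn$. For bounded $b$, the element $b'$ and its derivatives in $(\log\xi,b)$ are $\lee1$. Define
\[
\Phi_{1,\xi,b}=\pi(b^{-1}a_\xi^{-1})\varphi[w_\xi(\cdot-q)],\qquad\Phi_{2,\xi,b}=\pi(b'^{-1}a_\xi^{-1})\varphi[\widetilde w_\xi].
\]
The two automorphic factors in \eqref{6eq: J} are then $\Phi_{2,\xi,b}(\kappa^+(g))$ and $\overline{\Phi_{1,\xi,b}(g)}$, for every $b$. Average over $b$ against a fixed bump function, and unfold $[\RN]$ by a smooth partition of unity. This gives
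\[
J=\int_\RG\varpi(g)e(US^+(g))\Phi_{2,\xi,b}(\kappa^+(g))\overline{\Phi_{1,\xi,b}(g)}\nd g,
\]
where $\varpi$ is supported in a fixed compact subset of $\RN\RA\overline\RN$ and $\|\varpi\|_{C^1}\lee1$.

It remains to separate the vectors from $(\xi,b)$. Translation by $a_\xi^{-1}$ replaces $x$ by $x\xi/U$ and dilates $m$ and $c$ by bounded factors. Note that
\[
\widetilde w_\xi\Big(\frac{x\xi}U\Big)=U^{1/4}\eta\Big(\sqrt U\log\frac xU\Big)\mathsf a\Big(\frac{x\xi}U\Big)e\Big(\frac{\Lambda(x-U)^2}{xU\xi}\Big).
\]
By \eqref{6eq: critical}, $\pi(a_\xi^{-1})\varphi[\widetilde w_\xi]$ is thus a packet, and so are its derivatives in $\log\xi$. The same holds for $\pi(a_\xi^{-1})\varphi[w_\xi(\cdot-q)]$. By \eqref{4eq: operators} and Proposition \ref{prop: tame}, every fixed derivative of $\Phi_{i,\xi,b}$ in the five variables $(\log\xi,b)$ is tame.

After a smooth cutoff, expand each $\Phi_{i,\xi,b}$ in a Fourier series in these variables. By partial integration, the coefficient of index $\mathbf k\in\BZ^5$ is $(1+|\mathbf k|)^{-10}$ times a tame vector. The characters are absorbed into $\varpi$, which multiplies its $C^1$ norm by $O(1+|\mathbf k_1|+|\mathbf k_2|)$. Applying Proposition \ref{prop: shear} term by term, we get $J\lee U^{-c_0}$.

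There are $\lee1$ pairs $(q,X)$ in \eqref{6eq: critical}, and we may assume $c_0\leqslant1$. Their total contribution is therefore
\[
\ll MT^{1-c_0/2+C_0\delta}
\]
for an absolute constant $C_0$. If $\delta$ is small enough, this is $O(MT^{1-\delta})$. This proves Theorem \ref{thm: asymptotic}, and with it Theorem \ref{thm: main}. \qed

\end{document}
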